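# Drawing Graphs with $k$ Crossings in $2^{O(k)}n$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an $n$-vertex graph $G$ and an integer $k$, the crossing number problem asks for a drawing of $G$ in the plane with at most $k$ crossings. Grohe conjectured that it can be solved in $2^{O(k)}n$ time; the best previous bound is $2^{O(k\log k)}n$. We prove the conjecture with a deterministic algorithm. Within the same time we can find at most $k$ edges whose deletion makes $G$ planar, if such edges exist. For this second problem the bound is optimal under the Exponential Time Hypothesis. Both results rest on a counting lemma: in a fixed plane graph with $t$ labeled vertices, the subgraphs with at most $N$ edges have only $2^{O(N+t)}$ labeled topological types.

## 1 Introduction

A graph that is not planar can still be drawn in the plane if some edges are allowed to cross or are left out. Keeping these defects few is a classical task of topological graph theory, and the number of crossings also gives lower bounds on the area of VLSI layouts [22]. This paper studies the two standard forms of the task.

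**Problem 1 (the crossing number (CN) problem).**
- **Input:** A simple graph $G$ with $n$ vertices and an integer $k\ge1$.
- **Question:** Can $G$ be drawn in the plane with at most $k$ crossings?

**Problem 2 (the edge planarization (EP) problem).**
- **Input:** A simple graph $G$ with $n$ vertices and an integer $k\ge1$.
- **Question:** Can $G$ be made planar by deleting at most $k$ edges?

We solve both problems deterministically in $2^{O(k)}n$ time. When the answer is yes, the algorithm returns an optimal drawing or an optimal edge set. For the CN problem this proves a conjecture of Grohe [14].

Our starting point is the common-face embedding problem of Chen, He, and Kao [5], which asks for a plane embedding in which prescribed vertex sets meet common faces. If the crossed edges of a drawing are removed, what remains is such an embedding, since the ends of two crossing edges lie on a common face. In the CN problem, however, the constraints are not given, and there are $n^{\Theta(k)}$ ways to choose them. We show that $2^{O(k)}$ choices represent all the others.

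The CN problem is NP-complete [13]. Grohe [14] solved it in $f(k)n^2$ time, and Kawarabayashi and Reed [21] outlined $f(k)n$-time algorithms for both problems, in each case with a very large function $f$. After work of Colin de Verdière and Magnard [7], Lokshtanov, Panolan, Saurabh, Sharma, Xue, and Zehavi [23] obtained $2^{O(k\log k)}n$ for the CN problem. To our knowledge this is the best previous bound, and no $2^{O(k)}n^{O(1)}$ bound was known for either problem. Jansen, Lokshtanov, and Saurabh [20] obtained $2^{O(k\log k)}n$ for planarization by vertex deletion.

Two known barriers explain why the factor $\log k$ is hard to remove. First, dynamic programming must ordinarily record the order of $\Theta(k)$ labeled vertices along faces. For vertex deletion in graphs of treewidth $w$, the resulting cost $2^{\Theta(w\log w)}$ is necessary under the Exponential Time Hypothesis (ETH) [27]. Second, the CN problem has no polynomial kernel unless NP $\subseteq$ coNP/poly [17]. We do not enumerate partial drawings. We fix one embedding of a large planar subgraph and enumerate the ways of cutting it open.

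Section 2 gives definitions and states the main theorem (Theorem 2.4). Section 3 solves the base case, in which the edges that may be crossed are known. Sections 4 and 5 reduce the theorem to a special case, and Section 6, which contains the main new ideas, solves that case. Section 7 lists open problems.

## 2 Basics and the main results

### 2.1 Basic definitions

Graphs may have loops and parallel edges unless they are called simple. The *size* $|G|$ is the number of vertices and edges of $G$. Plane graphs are drawn on the sphere, and logarithms are to base 2. We identify an edge set $Q$ with the subgraph it forms, and $\partial Q$ is the set of vertices incident both with $Q$ and with an edge outside $Q$. An edge set $X$ is *planarizing* if $G-X$ is planar.

In a *weighted* graph each edge $e$ has a positive integer weight $w(e)$. Deleting $e$ costs $w(e)$, and a crossing of $e$ and $e'$ costs $w(e)w(e')$. To *solve* either problem means to find a solution of minimum cost or to report that this cost exceeds $k$.

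Every edge has four *flags*, one for each choice of an end and a side. An *embedding* of a graph without isolated vertices is a perfect matching of the flags, whose pairs are called *corners*. It is required that the flags at each vertex form a single cycle in which corners alternate with pairs of flags at the same edge end. The *faces* are the cycles in which corners alternate with pairs of flags on the same edge side. An embedding with $v$ vertices, $e$ edges, $f$ faces, and $c$ components comes from a plane drawing if and only if

$$v-e+f=2c, \tag{1}$$

and it is then called *planar* [31]. Two embeddings are *alike* if they become equal after the names of the two sides are exchanged on some edges. Homeomorphic plane drawings, including mirror images, give alike embeddings.

A *patch* is a graph with distinguished vertices called *terminals*. Patches $P$ and $P'$ with the same terminals are *equivalent* if, for every graph $F$ that meets them only in terminals, $P\cup F$ is planar exactly when $P'\cup F$ is.

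**Lemma 2.1 (see [10, 12]).** *Given a planar patch with $b$ terminals, an equivalent patch of size $O(b)$ can be computed in linear time.*

A *noose* of a plane graph is a simple closed curve that meets the graph only in vertices. We use the following form of the geometric separator theorem of Miller, Teng, Thurston, and Vavasis [25].

**Lemma 2.2.** *Let $R$ be a simple plane graph and $T$ a set of at least five vertices. There is a probability distribution on nooses of $R$ with these properties.*

1. *Each of the two open discs bounded by the noose contains at most $3|T|/4$ vertices of $T$.*
2. *For every vertex set $U$, the expected number of vertices of $U$ on the noose is at most $2\sqrt{|U|}$.*

**Proof.** Extend $R$ to a simple triangulation and represent it by touching spherical caps, using Koebe's theorem. Place each vertex inside its cap. After a suitable Möbius transformation, every closed hemisphere contains at least $|T|/4$ vertices of $T$ [25]. In particular, every cap is smaller than a hemisphere. Draw each edge by two geodesic segments through the point of tangency.

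Choose a uniformly random great circle. Inside every cap that it crosses, replace it by two geodesic segments through the vertex of that cap. Almost surely this gives a noose satisfying Statement 1. A cap of angular radius $\rho$ is crossed with probability $\sin\rho$ and has area at least $\pi\sin^2\rho$. Hence the squares of these probabilities sum to at most 4, and Statement 2 follows from the Cauchy–Schwarz inequality. ∎

### 2.2 A lower bound

The following routine reduction shows that our bound for the EP problem is tight.

**Observation 2.3.** *Under ETH, the EP problem has no $2^{o(k)}n^{O(1)}$-time algorithm.*

**Proof.** Under ETH, the existence of a Hamiltonian path in a connected bipartite graph $J$ with $m$ edges cannot be decided in $2^{o(m)}$ time; this follows from [19] by the standard linear-size reductions. Let $J$ have $n\ge3$ vertices. Add adjacent vertices $a$ and $b$ joined to all of $J$, and let $k=m-n+1$. A solution exists exactly when the new graph contains a spanning triangulation, and a Hamiltonian path gives one.

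Conversely, every face of such a triangulation contains $a$ or $b$. So the edges kept from $J$, of which there are at least $n-1$, form a graph of maximum degree two. A cycle in this graph spans a bipyramid with $a$ and $b$ whose triangles are all faces, so the cycle is Hamiltonian. If there is no cycle, the kept edges form a Hamiltonian path. ∎

### 2.3 The main theorem

A *core* is a simple biconnected nonplanar weighted graph with the following property: if $Q$ is a set of at least two edges and $\partial Q=\{u,v\}$, then $Q+uv$ is nonplanar.

**Theorem 2.4.** *The CN and EP problems can be solved deterministically in $2^{O(k)}n$ time.*

**Proof.** We distinguish three special cases of each problem.

- *Case M1:* A planarizing set $X$ of $O(k)$ edges is given. The graph need not be simple.
- *Case M2:* The graph is a core, and a planarizing set $X$ of $O(k)$ edges is given.
- *Case M3:* The graph is weighted, a planarizing set $Y$ of $O(k)$ edges is given, and only edges of $Y$ may be crossed or deleted.

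Theorem 3.2 solves Case M3 in $2^{O(k)}|G|$ time. Theorem 4.3 reduces the present theorem to Case M1, and Theorem 5.1 reduces Case M1 to Case M2. Theorem 6.1 solves Case M2 in $2^{O(k)}|G|$ time by means of Case M3. ∎

## 3 Solving Case M3 where the crossable edges are given

Let $J$ be a graph in which some vertices, called *points*, have weights. A *pairing* is a partition of the points into pairs. Its cost is the sum, over the pairs, of the product of the two weights. It is *feasible* if identifying the two points of each pair gives a planar graph.

**Lemma 3.1.** *A feasible pairing of minimum cost, if there is one, can be found in $2^{O(|J|)}$ time.*

**Proof.** Let $m$ be the number of vertices after the identifications. We may delete loops and parallel copies of edges. If more than $13m$ edges remain, no pairing is feasible, since at most $m$ edges become loops and at most four become parallel to each other. If $m$ is below a suitable constant, we try all pairings.

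Otherwise consider an optimal pairing and a plane drawing of the resulting graph. Apply Lemma 2.2 to its underlying simple graph, with $T$ and $U$ consisting of all vertices. Some noose passes through at most $2\sqrt m$ vertices and has at most $3m/4$ vertices strictly on each side. We try all $2^{O(m)}$ possibilities for

1. the vertices and pairs of points on the noose, with their cyclic order; and
2. the side of every other vertex and of every edge.

We discard the possibilities that are inconsistent or violate the size bounds, and we identify the chosen pairs. For $i=1,2$, let $J_i$ consist of side $i$, the vertices on the noose, a cycle through these vertices in the chosen order, and a new hub adjacent to all of them. The cycle is omitted if it would have fewer than three vertices. We solve $J_1$ and $J_2$ recursively and keep the cheapest combined pairing.

For the correct possibility, the optimal pairing restricts to feasible pairings of $J_1$ and $J_2$. Conversely, take any feasible pairing of $J_i$ and a plane drawing of the result. Anything drawn in a triangle of the wheel at the hub is attached only to two consecutive rim vertices, so it can be flipped across their rim edge. Thus side $i$ can be drawn in a disc with the noose vertices on the boundary in the chosen order. This is also clear when the cycle is omitted. The two discs glue to a plane drawing.

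The running time satisfies $\tau(m)\le 2^{O(m)}\tau(3m/4+2\sqrt m+1)$, so $\tau(m)=2^{O(m)}$. ∎

**Theorem 3.2.** *Case M3 can be solved in $2^{O(k)}|G|$ time.*

**Proof.** For the EP problem, try all subsets of $Y$.

For the CN problem, regard $G-Y$ as a patch whose terminals are the ends of the edges of $Y$. Replace it by an equivalent patch of size $O(k)$, using Lemma 2.1. Try all $2^{O(k)}$ vectors $(n_e)_{e\in Y}$ of nonnegative integers with sum at most $2k$. For each vector, add every $e\in Y$ as a path with $n_e$ inner points of weight $w(e)$, and apply Lemma 3.1.

A drawing of cost at most $k$ gives a feasible pairing of the same cost for one of the vectors. Conversely, a feasible pairing stays feasible when $G-Y$ is put back, and a linear-time planarity algorithm finds an embedding. At each identified pair, two paths either cross or touch. Removing touchings and self-crossings gives a drawing of $G$ of no greater cost. ∎

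## 4 Reducing Theorem 2.4 to Case M1 where a planarizing set is given

We shrink $G$ by a constant factor, solve the smaller instance, and lift its solution to a planarizing set of $O(k)$ edges. This recursion follows the scheme of Bodlaender [3]. The replacement of small pieces and the proof of the next lemma follow ideas from [2, 4].

A *minor* of a patch is obtained by deleting edges, deleting isolated nonterminals, and contracting edges that have a nonterminal end. For a *topological minor*, the only contractions allowed are those that suppress a nonterminal of degree two.

**Lemma 4.1.** *There is a constant $c\ge1$ such that every planar patch with $b$ terminals has an equivalent topological minor with at most $cb$ edges.*

**Proof.** Call a planar patch *minimal* if it has no equivalent proper minor. It suffices to show that minimal patches have $O(b)$ edges. Indeed, suppose $P'$ is an equivalent minor of $P$ with $O(b)$ edges, and take a smallest subgraph of $P$ that has $P'$ as a minor. It lies between $P'$ and $P$, so it is equivalent to both, and it is a subdivision of a patch with $O(b)$ edges.

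Let $f(b)$ be the supremum of the number of edges of a minimal patch with at most $b$ terminals. By Lemma 2.1, planar patches with $b$ given terminals form finitely many equivalence classes. Among infinitely many patches with the same terminals, one is a minor of another [28]. Hence each class has finitely many minimal members, and $f(b)$ is finite. Also, every edge set $Q$ of a minimal patch is itself minimal when its terminals are $\partial Q$ and the original terminals in $Q$.

We claim that a minimal patch $P$ has treewidth $O(\sqrt b)$. We may assume that $P$ is connected, and we fix a plane drawing. A planar graph of treewidth $h$ has a grid minor of side $\Omega(h)$ [29]. So if the claim fails, some $5\times5$ subgrid lies in a closed disc that is bounded by its outer cycle and contains no terminal. Let $C$ be a cycle of $P$ corresponding to its middle cycle. All terminals lie in the bridge of $C$ that contains the outer cycle, and the center of the subgrid lies in another bridge.

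A graph with a cycle $C$ is planar exactly when the union of $C$ with each bridge is planar and the overlap graph of the bridges is bipartite [26]. Attaching a graph $F$ at the terminals changes neither the overlap graph nor the central bridge. Deleting that bridge therefore gives an equivalent patch, contrary to minimality. This proves the claim.

A separation of order $O(\sqrt b)$ that balances the terminals now gives $f(b)\le f(b_1)+f(b_2)$, where $b_i\le 2b/3+O(\sqrt b)$ and $b_1+b_2\le b+O(\sqrt b)$. Thus $f(b)=O(b)$. ∎

Let $r$ be a constant chosen below. A *cell* of $G$ is a loop, a pair of parallel edges, or the set of all edges incident with a connected vertex set, provided that it has at most $r$ edges. A cell $Q$ is viewed as a patch with terminals $\partial Q$. It is *shrinkable* if it is planar and has an equivalent topological minor with fewer edges. A fixed finite table lists the shrinkable cells and their replacements.

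**Lemma 4.2.** *For a suitable $r$, if $G$ has $m\ge96ck$ edges and a planarizing set of at most $k$ edges, then $G$ has at least $m/(2r)$ edge-disjoint shrinkable cells.*

**Proof.** Delete the planarizing set. By Frederickson's division theorem [11], applied after subdividing the edges, the remaining edges can be partitioned into sets $E_i$ of at most $r$ edges such that

$$\sum_i b_i\le \kappa m/\sqrt r+2k .$$

Here $b_i=|\partial E_i|$ is measured in $G$, and $\kappa$ is an absolute constant.

Split $E_i$ into its bridges with respect to $\partial E_i$. These are the edges with both ends in $\partial E_i$ and the components of $E_i-\partial E_i$ with their incident edges. By planarity, the bridges with at least three attachments have at most $6b_i$ attachments in total, and those with two attachments use at most $3b_i$ distinct pairs. A bridge with at most one attachment shrinks to nothing. If several bridges use the same pair $\{u,v\}$, each remains planar when $uv$ is added. Those with two or more edges then shrink to one edge, and the single edges can be grouped into parallel pairs with at most one left over.

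So disjoint shrinkable cells cover all of $E_i$ except for bridges that cannot be shrunk and have at most $12b_i$ attachments in total. These have at most $12cb_i$ edges by Lemma 4.1. Choose $r\ge2$ with $12c\kappa/\sqrt r\le1/8$. Then at most $m/8+24ck+k\le m/2$ edges of $G$ are uncovered. ∎

**Theorem 4.3.** *Theorem 2.4 holds if Case M1 can be solved in $2^{O(k)}|G|$ time.*

**Proof.** Reject an input with more than $3n+k$ edges. We first solve the EP problem recursively, discarding isolated vertices. If the current graph $G$ has $m<96ck$ edges, apply Case M1 with $X=E(G)$.

Otherwise find a maximal family of edge-disjoint shrinkable cells. This takes $O(m)$ time, since there are $O(m)$ cells of the third kind and parallel edges can be grouped by radix sorting. A cell meets at most $r$ of the cells in Lemma 4.2, so we may reject if the family has fewer than $m/(2r^2)$ members. Otherwise shrink all its members. The resulting graph $G'$ has at most $(1-1/(2r^2))m$ edges. It is a topological minor of $G$, so if it has no planarizing set of at most $k$ edges, neither does $G$.

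Suppose that the recursive call returns a set $Y'$. Let $X$ consist of the edges of $Y'$ outside the replacements, together with every cell whose replacement meets $Y'$. Then $|X|\le rk$. Also $G-X$ is planar, because the other cells are equivalent to their replacements. Case M1 now solves the EP problem for $G$. The sizes decrease geometrically, so the total time is $2^{O(k)}n$.

A graph with a drawing that has at most $k$ crossings has a planarizing set of at most $k$ edges. So for the CN problem we first solve the EP problem, and then either reject or apply Case M1 once more. ∎

## 5 Reducing Case M1 to Case M2 where $G$ is a core

The *SPQR tree* of a biconnected graph with at least three edges is its unique decomposition by 2-sums into *skeletons* that are cycles, bonds, or simple triconnected graphs. Each skeleton has at least three edges, and no two cycles and no two bonds are adjacent. A skeleton has one *virtual* edge for each incident tree edge, and its other edges are *real*. The tree can be computed in linear time. The planar embeddings of the graph are obtained by gluing planar embeddings of the skeletons along the virtual edges [8, 15].

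The reduction below is the nonplanar core reduction of Chimani and Gutwenger [6].

**Theorem 5.1.** *If Case M2 can be solved in $2^{O(k)}|G|$ time, then so can Case M1.*

**Proof.** Both costs are additive over blocks, so let $G$ be a nonplanar block with unit weights. Suppose that $\partial Q=\{u,v\}$ and $Q+uv$ is planar. Replace $Q$ by an edge $uv$ whose weight $\lambda$ is that of a minimum $u$–$v$ cut in $Q$.

This preserves both optima. In one direction, $Q$ can be drawn along the new edge so that every edge crossing it passes through a minimum cut, and deleting the new edge corresponds to deleting that cut. In the other direction, $Q$ carries a $u$–$v$ flow of value $\lambda$, and the new edge can follow the flow path crossed by the least total weight from outside $Q$. A deletion set either contains a $u$–$v$ cut of $Q$ or leaves a $u$–$v$ path in it.

Apply the replacement repeatedly to leaves of the SPQR tree that have planar skeletons, and then to parallel edges and to the two edges at a vertex of degree two. Weights may be capped at $k+1$, so all minimum cuts take $O(k|G|)$ time in total. Afterwards, whenever $|Q|\ge2$ and $\partial Q=\{u,v\}$, the graph $Q+uv$ has a nonplanar skeleton as a minor. So the result is a core. The edges that stand for sets meeting $X$ form a planarizing set of at most $|X|$ edges. ∎

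## 6 Case M2 where $G$ is a core

**Theorem 6.1.** *Case M2 can be solved in $2^{O(k)}|G|$ time.*

Section 6.1 outlines the proof. Sections 6.2 and 6.3 count and list the small subgraphs of a plane graph. Sections 6.4 and 6.5 show that one such subgraph describes an optimal solution, and Section 6.6 gives the algorithm.

### 6.1 Basic ideas

By removing from $X$ edges that join different components of $G-X$, we may assume that $G-X$ is connected. The set $X$ is nonempty because $G$ is nonplanar.

Subdivide every edge of $G$ by a *midpoint*. For $Y\supseteq X$, let $G_Y$ be obtained by splitting the midpoint of each edge of $Y$ into two leaves. The resulting pendant edges are *stubs*. All the graphs $G_Y$ have the same flags, and $H=G_X$ is connected and planar. A *completion* of $G_Y$ is a graph $F$ that meets $G_Y$ only in leaves and for which $G_Y\cup F$ is planar. For example, a drawing in which only edges of $Y$ are crossed gives a completion, formed by the middle parts of these edges with their crossings made into vertices.

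We fix a carefully chosen embedding $\Pi_0$ of $H$. We show that every completion can be realized by opening $O(|Y|)$ corners of $\Pi_0$ and matching the freed flags in a new way. The opened corners form a small plane graph, and only its topological type matters. There are few types, and one example of each can be found quickly.

### 6.2 Counting patterns

A *host* is a simple plane graph $R$ with positive integer edge weights and a set of terminals. A *pattern* is a set $W$ of edges of $R$, and its weight is the sum of their weights. Its *picture* is the plane graph formed by $W$ and all the terminals. Two patterns have the same *type* if an orientation-preserving homeomorphism of the sphere maps one picture isomorphically onto the other, preserves weights, and fixes every terminal.

**Lemma 6.2.** *In a host with $t$ terminals, the patterns of weight at most $N$ have $2^{O(N+t)}$ types.*

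**Proof.** Let $\Phi(N,t)$ be the maximum number of types over all such hosts. A picture can be made connected by adding $O(N+t)$ edges, and there are $2^{O(m)}$ connected plane graphs with $m$ edges up to homeomorphism [30]. After marking the added edges and the terminals, distributing the weights, and naming the terminals, we obtain

$$\Phi(N,t)\le 2^{c_0(N+t)}\,t! \tag{2}$$

for a constant $c_0$. The task is to remove the factor $t!$.

Let $\alpha(t)$ be the least number, not smaller than $c_0+1$, such that $\Phi(N,t')\le2^{\alpha(t)(N+t')}$ for all $N$ and all $t'\le t$. It is finite by (2). We show that for large $t$,

$$\log\Phi(N,t)\le \alpha(0.8t)\bigl(1+O(t^{-1/3})\bigr)(N+t). \tag{3}$$

This gives $\alpha(t)\le \alpha(0.8t)(1+O(t^{-1/3}))$. The product of these factors along a geometric sequence converges, so $\alpha$ is bounded and the lemma follows.

If $N\ge t\log t$, then (3) follows from (2). Otherwise fix a host and choose one pattern of each type. Each picture has at most $2N+t$ vertices. Let $s=\lceil4\sqrt{2N+t}\rceil$, so $s\le t^{2/3}$ for large $t$. Apply Lemma 2.2 with $T$ the set of terminals. By Markov's inequality, each chosen picture has at most $s$ vertices on the random noose with probability at least $1/2$. Hence one noose $\gamma$ has this property for at least half of the chosen patterns. We count only these patterns. In particular, at most $s$ terminals lie on $\gamma$.

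For $i=1,2$, form a host $R_i$ from the part of $R$ in the $i$th closed disc bounded by $\gamma$. In the other disc place a new terminal, the hub, and join it by a spoke of weight one to every vertex on $\gamma$. The numbers $t_i$ of terminals satisfy

$$t_i\le 3t/4+s+1\le0.8t,\qquad t_1+t_2\le t+s+2 .$$

For a counted pattern $W$, let $W_i$ consist of its edges in the $i$th disc and the spokes to the vertices of its picture on $\gamma$. The weights of $W_1$ and $W_2$ sum to at most $N+2s$.

The curve $\gamma$ passes through the ends of these spokes and encloses the spokes and nothing else of the picture of $W_i$. This determines it up to isotopy. So the type of $W_i$ determines, up to homeomorphism, the $i$th disc with its part of the picture of $W$. The two discs have at most $s$ marked boundary points, and the gluing is determined by the partner of one of them. Thus each pair of types of $W_1$ and $W_2$ comes from at most $s$ types of $W$. Summing over the weight of $W_1$ gives

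$$\Phi(N,t)\le 2s\,(N+2s+1)\,2^{\alpha(0.8t)(N+t+3s+2)},$$

which implies (3). ∎

### 6.3 Listing patterns

The next lemma combines Lemma 6.2 with Baker's layering [1] and with dynamic programming over embedded subgraphs, as used by Dorn [9].

**Lemma 6.3.** *Given a connected host $R$ with $t$ terminals and an integer $N$, we can compute in $2^{O(N+t)}|R|$ time a list of $2^{O(N+t)}$ patterns of weight at most $N$ in which the type of every such pattern occurs.*

**Proof.** We may assume that $R$ has at least four vertices. Extend it to a simple triangulation $\Delta$ and compute a breadth-first search tree. For $a\in\{0,\dots,N\}$, call an edge *forbidden* if it joins levels $i$ and $i+1$ with $i\equiv a\pmod{N+1}$. Every pattern of weight at most $N$ avoids the forbidden edges for some $a$. We treat each $a$ separately and concatenate the lists.

*A decomposition by short nooses.* Each triangle has zero or two forbidden edges. Subdivide the forbidden edges, and join the two new vertices in each triangle that has them. Call the result $\Delta'$. Its faces have at most four sides, and the new vertices form disjoint cycles called *rings*. Choose a spanning tree of $\Delta'$ that consists of

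- the search-tree edges that are not forbidden, and the deeper halves of those that are;
- all but one edge of each ring; and
- one edge from each ring to the level just above it.

Rings between the same two levels are not nested, since all shallower vertices are connected to the root. So every deeper vertex is separated from the root by exactly one of these rings. It follows that the fundamental cycle of a nontree edge stays within one band of at most $N+1$ levels and its adjacent rings. It therefore has at most $2N+2$ vertices of $\Delta$.

The duals of the nontree edges form a tree on the faces of $\Delta'$. Root it, and assign each nonforbidden edge of $R$ to one of its incident faces. For a face $\varphi$, let $E_\varphi$ be the set of edges assigned to its subtree. If $\varphi$ is not the root, these faces form a disc bounded by a fundamental cycle. A slight perturbation of the cycle gives a curve $\gamma_\varphi$ that separates $E_\varphi$ from the other nonforbidden edges of $R$ and passes through at most $2N+2$ vertices of $R$.

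*The tables.* Call two patterns in $E_\varphi$ *interchangeable* if their unions with every set of nonforbidden edges of $R$ outside $E_\varphi$ have the same type. From the leaves upward, we compute a table for $\varphi$ such that every pattern in $E_\varphi$ of weight at most $N$ is interchangeable with an entry.

Form all unions of one entry from each child and a subset of the edges assigned to $\varphi$, and discard those of weight above $N$. Replacing the parts of a pattern one at a time shows that this collection has the required property. At the root, keep one pattern of each type.

At any other face, prune the collection as follows. Turn $\gamma_\varphi$ into a cycle with $O(N)$ unit-weight edges by inserting at least three new vertices, so that each of its edges has a new end. Consider the host formed by $E_\varphi$, this cycle, and the terminals in the closed disc. Make all vertices of the cycle terminals. Add the cycle to each pattern, and keep one pattern of each resulting type. By Lemma 6.2, $2^{O(N+t)}$ patterns remain. A homeomorphism between two of these pictures preserves the cycle and its sides, so it can be taken to be the identity on and outside the cycle. Hence a discarded pattern is interchangeable with a retained one.

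*Running time.* Each picture can be constructed in $(N+t)^{O(1)}$ time. Its rotations are read from $\Delta'$, and the vertices on $\gamma_\varphi$ are listed by skipping over rings. To find the nesting of its components, note that a cycle separates two faces of $\Delta'$ exactly when the dual-tree path between them crosses it an odd number of times. This needs $O(1)$ ancestor tests for each of the $O(N)$ nontree edges of the cycle. Two pictures can be compared in polynomial time by plane graph isomorphism. So each face takes $2^{O(N+t)}$ time. ∎

### 6.4 Aligned embeddings

An arbitrary embedding of $H$ will not do, because bringing two vertices onto a common face may require a long sequence of flips. We perform these flips in advance. Related choices of embeddings are used for edge insertion [16] and for dynamic planarity testing [18]. In this subsection and the next, we ignore midpoints that have not been split.

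Let $B$ be a simple biconnected planar graph. A *strip* is a path in its SPQR tree all of whose nodes have degree two in the tree. The *body* of the strip is the 2-sum of its skeletons, and it retains two virtual edges, one at each end. Every planar embedding of $B$ induces one of the body. An embedding of the body is *straight* if some face contains both virtual edges. An embedding of $B$ is *aligned* if it is straight on every strip whose body has a straight embedding.

**Lemma 6.4.**

1. *An embedding that is straight on a strip is straight on every subpath of the strip.*
2. *All straight embeddings of a body are alike.*
3. *An aligned embedding of $B$ can be computed in linear time.*

**Proof.** Gluing two skeletons merges the two faces at a virtual edge of one with the two faces at its copy in the other. So a face containing both virtual edges of the body is composed of one face from each skeleton, each containing both virtual edges of that skeleton. This proves Statement 1.

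Statement 2. Since $B$ is simple, a bond in a strip has exactly three edges. Hence all planar embeddings of a skeleton in the strip are alike. Unless the skeleton is a cycle, at most one face contains both virtual edges. The same bound then holds for a body that is not a cycle. Glue the skeletons in order. If neither graph being glued is a cycle, straightness determines the gluing. If one is a cycle, the two gluings give alike embeddings, because a reflection fixes the cycle and exchanges its faces.

Statement 3. Call a node of degree two *passable* if its skeleton has a face containing both virtual edges. Along each maximal path of passable nodes, glue the skeletons so that such faces merge into one. These paths are disjoint, and the remaining gluings may be arbitrary. ∎

From now on, $\Pi_0$ is a planar embedding of $H$ that is aligned on every block with at least three edges.

### 6.5 Opening few corners

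**Lemma 6.5.** *Let $Y\supseteq X$, and let $F$ be a completion of $G_Y$. Then $G_Y\cup F$ has a planar embedding that contains all but $O(|Y|)$ corners of $\Pi_0$, including all corners at midpoints of edges outside $Y$.*

**Proof.** Let $\Gamma=G_Y\cup F$, and start with any planar embedding $\Pi_1$ of $\Gamma$. Both $\Pi_0$ and $\Pi_1$ induce planar embeddings of $G_Y$. We partition the edges of $G_Y$ into *parts* and modify $\Pi_1$ so that

(a) the two embeddings are alike on every part; and

(b) in each of them, only $O(|Y|)$ corners join different parts.

This suffices. By (a), we may rename edge sides in $\Pi_1$ so that both embeddings induce the same matching on each part, and so that they agree at all unsplit midpoints. Suppose that a corner of $\Pi_0$ lies within a part but is missing from $\Pi_1$. Then each of its flags is at a leaf of $G_Y$ or is matched by $\Pi_1$ to another part. By (b), only $O(|Y|)$ corners are missing in total.

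*Step 1: cut vertices.* Since $G$ is biconnected, every leaf of the block-cut forest of $G_Y$ is a stub. A *chain* is the union of the blocks on a maximal path of nodes of degree two in this forest, if the path contains a block. There are $O(|Y|)$ chains and $O(|Y|)$ other blocks. Make each stub and each chain a part.

Let $Q$ be a chain with at least two edges and with end vertices $u$ and $v$. Then $\partial Q=\{u,v\}$ in $G$, so $Q+uv$ is nonplanar by the definition of a core. Hence $\Gamma$ has no $u$–$v$ path outside $Q$. We may therefore embed $Q$ as in $\Pi_0$ and reattach the rest of $\Gamma$ at the cut vertices $u$ and $v$. This keeps the embeddings of all other chains. So (a) holds for chains and stubs.

In a planar embedding, the edges of two blocks do not interleave at a cut vertex. A vertex in $d$ blocks thus has at most $2d$ corners that join different blocks. Apart from those inside chains, there are $O(|Y|)$ such corners in either embedding.

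*Step 2: the remaining blocks.* Let $B$ be a remaining block. *Mark* each edge of $B$ that forms a corner with an edge outside $B$ in $\Pi_0$ or $\Pi_1$. There are $O(|Y|)$ marks over all blocks.

Every leaf of the SPQR tree of $B$ has a marked real edge. Otherwise its real edges would form a set $Q$ with $|Q|\ge2$, with $\partial Q=\{u,v\}$ in $G$, and with $Q+uv$ planar, which is impossible in a core. Consider the maximal strips that have no marked real edge. If such a strip has at least three nodes, its *inner strip* is obtained by dropping its two end nodes. The real edges of each inner strip form a part, and so do the real edges of each node outside the inner strips.

Over all blocks, $O(|Y|)$ tree edges lie outside the inner strips. In an embedding of $B$, exactly four corners join the two sides of any one tree edge. Together with Step 1, this proves (b). Property (a) holds for a part from a single node, because its skeleton is triconnected, is a cycle, or is a bond with at most one real edge.

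*Step 3: inner strips.* Fix a maximal unmarked strip with at least three nodes. Let $Q$ be its set of real edges, and let $B_L$ and $B_R$ be the edge sets of $B$ beyond its two ends. Let $uv$ and $u'v'$ be the corresponding virtual edges. An embedding of $B$ is straight on the strip exactly when some face meets both $B_L$ and $B_R$ in an edge.

Let $(J,\Pi)$ be either $(\Gamma,\Pi_1)$ or $(H,\Pi_0)$, and suppose that $\Pi$ is not straight on the strip. Every bridge of $B$ in $J$ lies in one face of $B$ and is attached only in corners formed by marked edges. No edge of $Q$ is marked, and no face has edges of both $B_L$ and $B_R$. So each bridge is attached only in corners of $B_L$ or only in corners of $B_R$. Consequently

$$J=J_L\cup Q\cup J_R, \tag{4}$$

where $J_L\supseteq B_L$ meets the rest only in $u,v$, and $J_R\supseteq B_R$ meets the rest only in $u',v'$. Moreover, $\Pi$ is obtained by gluing embeddings of $J_L+uv$, the body, and $J_R+u'v'$. There are now two cases.

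*Case 1: $\Pi_1$ is not straight on the strip.* In (4) for $\Gamma$, replace the embedding of the body by the one induced by $\Pi_0$. The result is planar and is alike to $\Pi_0$ on $Q$. No corner involving an edge outside $B$ changes, and neither does the embedding induced on any part outside $Q$.

*Case 2: $\Pi_1$ is straight on the strip.* By Lemma 6.4(1), it is straight on the inner strip. We claim that $\Pi_0$ is straight there as well. This is immediate if $\Pi_0$ is straight on the whole strip. Otherwise (4) holds for $H$. Let $B'$ be the block of $H$ that contains $B$. Its SPQR tree is obtained by attaching decompositions of its two sides to the ends of the strip, and then merging two adjacent cycles or bonds at either junction if necessary. Only the end nodes of the strip can be merged. So the inner strip is a strip of $B'$, and its body has a straight embedding. Since $\Pi_0$ is aligned, the claim follows. By Lemma 6.4(2), the two embeddings are alike on the inner strip.

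Treating all the strips in turn establishes (a). ∎

### 6.6 The algorithm and its analysis

Construct a plane host $R$ from $\Pi_0$. It has a node for every vertex, face, and corner of $H$. A corner $x$ at vertex $v$ in face $\varphi$ gives a path $v,x,\varphi$. The edge $x\varphi$ has weight 1. The edge $vx$ has weight $2+w(e)$ if $v$ is the midpoint of an edge $e\notin X$, and weight 2 otherwise. The terminals are the $2|X|$ leaves of $H$. This host is simple and connected, and it has size $O(|G|)$.

For a set $A$ of corners, let $W(A)$ be the union of their paths. For a pattern $W$, let $Y(W)$ consist of $X$ and the edges of $G$ whose midpoints lie in its picture.

**Lemma 6.6.** *There is $N=O(k)$ with the following property. Let $Y\supseteq X$ satisfy $w(Y\setminus X)\le2k$, and let $F$ be a completion of $G_Y$. Then there is a pattern $W$ of weight at most $N$ such that the following holds for every pattern $W'$ of the same type. There is a weight-preserving bijection $Y\to Y(W')$, with a corresponding bijection of leaves, under which $F$ becomes a completion of $G_{Y(W')}$.*

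**Proof.** Take the embedding $\Pi_1$ of Lemma 6.5. Let $A$ consist of the corners of $\Pi_0$ that are missing from $\Pi_1$, together with all corners at the leaves of $H$ and at the midpoints of $Y\setminus X$. Then $W=W(A)$ has weight $3|A|+2w(Y\setminus X)=O(k)$.

Let a homeomorphism $h$ show that $W'$ has the type of $W$. Only corner nodes are incident with both an edge of weight 1 and a heavier edge. So $W'=W(A')$ for some $A'$, and $h$ preserves the three kinds of nodes. It maps midpoints to midpoints of edges of equal weight, and it fixes the leaves of $H$. This gives the bijection $Y\to Y(W')$.

Call the flags in the corners of $A$ *open*. After these corners are removed from $\Pi_0$, three relations remain on the open flags.

1. The paths left from the vertex cycles pair them. These pairs are given by the rotations of $W$ at its vertex nodes.
2. The paths left from the faces pair them. These pairs are given by the rotations of $W$ at its face nodes.
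3. Connection through edges and remaining corners partitions them. The classes are given by the regions of $W$.

For the third item, note that the faces of $R$ correspond to the edges of $H$, since $H$ is connected. Omitting the path of a corner merges the faces of the two edges that form it.

The two flags of a corner lie on the two sides of its path. So $h$ gives a bijection between the open flags of $A$ and of $A'$ that preserves all three relations. The embedding $\Pi_1$ consists of $\Pi_0\setminus A$ and a matching on the open flags and the flags of $F$. Transport this matching by the bijection, and add it to $\Pi_0\setminus A'$. Call the result $\Pi_1'$.

By the first relation, each midpoint in $W'$ is split into two vertices, each other vertex of $H$ has a single cycle, and $F$ is attached at the corresponding leaves. Thus $\Pi_1'$ is an embedding of $G_{Y(W')}\cup F$, with as many vertices and edges as $\Pi_1$. The same number of faces of $\Pi_0$ avoid $A$ and $A'$. By the second relation, the other faces of $\Pi_1$ and $\Pi_1'$ correspond bijectively. By the third relation, so do their components. Hence $\Pi_1'$ satisfies (1) and is planar. ∎

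**Proof of Theorem 6.1.** The algorithm has three stages.

1. Compute $\Pi_0$ by Lemma 6.4(3), and construct $R$.
2. Apply Lemma 6.3 to $R$ with the bound $N$ of Lemma 6.6.
3. For each listed pattern $W'$, solve Case M3 with the set $Y(W')$. Return the cheapest solution found, or reject if there is none.

The list has $2^{O(k)}$ patterns. Each $Y(W')$ contains $X$ and has $O(k)$ edges, so it is a valid input for Case M3. By Theorem 3.2 the total time is $2^{O(k)}|G|$, and every solution returned is valid. It remains to show that an optimum of cost at most $k$ is attained.

For the CN problem, take an optimal drawing. Its crossed edges have total weight at most $2k$, since $w(e)+w(e')\le2w(e)w(e')$. Let $Y$ consist of $X$ and these edges. Take short uncrossed end segments of the edges of $Y$ as the stubs. Let $F$ be the remaining parts of these edges, with each crossing made into a vertex. By Lemma 6.6, $F$ is a completion of $G_{Y(W')}$ for some listed $W'$. In a plane drawing of $G_{Y(W')}\cup F$, let each edge of $Y(W')$ follow the path of the corresponding edge of $Y$ through $F$. Since corresponding weights are equal, this draws $G$ at no greater cost, with crossings only on $Y(W')$.

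For the EP problem, let $D$ be an optimal deletion set and $Y=X\cup D$. Let $F$ join the two leaves of each edge in $X\setminus D$. By Lemma 6.6, for some listed $W'$ the image of $D$ in $Y(W')$ is a planarizing set of the same weight.

In both cases Stage 3 finds an optimal solution. ∎

## 7 Directions for further research

The exponent $O(k)$ is optimal for the EP problem under ETH, but we do not know whether it is optimal for the CN problem. A drawing with $k$ crossings is itself a planar object, so separator methods for patterns, such as those in [24], might give time $2^{o(k)}n^{O(1)}$.

A second question is whether planarization by vertex deletion can be solved in $2^{O(k)}n$ time. Lemmas 6.2 and 6.3 allow arbitrary degrees, but restoring a deleted vertex may require far more than $O(k)$ terminals.

Finally, our constants are large, and Lemma 4.1, which is used only to obtain the initial planarizing set, gives no explicit value for $c$. An algorithm with a small base of the exponent would be of practical interest.
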